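\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\js}{\langle v_*\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\Fi}{F_{\rm in}}
\newcommand{\Fo}{F_{\rm out}}

\begin{document}

\title[Stationary flows without angular cutoff]{Stationary flows of the Boltzmann equation without angular cutoff in a slab}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For molecular forces of infinite range, the kernel of the Boltzmann equation is not integrable in the deviation angle. We construct stationary solutions of this equation in a slab with mixed boundary conditions. The wall temperatures, the tangential wall velocities, the total mass and the Knudsen number are arbitrary. The result holds for $-1\le\gamma<1$ and $0<s<1$, which includes all inverse power forces $r^{-p}$ with $p\geq3$. The solutions satisfy the usual weak formulation, with no renormalization and no defect measure. The main difficulty is that no molecule crosses the slab without colliding. We show that fast molecules nevertheless stay close to the velocity with which they left the wall. This bounds the critical temperature tensor of the ES-BGK model from below at every point, and that tensor controls the coercivity of the collision operator. For $\gamma\geq0$ the solutions have moments of all orders and satisfy the conservation laws.
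\end{abstract}
\maketitle

\section{Introduction}

\subsection{Boltzmann equation without angular cutoff:}
A gas between two parallel plates, which have different temperatures or slide past each other, is the basic example of a steady state out of equilibrium. If the molecules interact at long range, most collisions are grazing and the collision frequency is infinite. The traditional remedy is Grad's cutoff, which discards these collisions. Under that cutoff, Arkeryd and Nouri \cite{AN98,AN00} solved the slab problem for large data. Their proof relies on the molecules that travel from a wall without colliding, and without cutoff there are no such molecules. To our knowledge, the existence of stationary solutions far from equilibrium has remained open for long-range forces. This is the problem treated here.

We consider
\begin{equation}\label{BE}
v_1\frac{\partial f}{\partial x}=\frac1{\rm Kn}Q(f,f),\qquad \int_0^1\!\int_{\R^3}f\,dv\,dx=m,
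\end{equation}
for $x\in(0,1)$ and $v\in\R^3$. The Knudsen number ${\rm Kn}>0$ and the mass $m>0$ are given, and
\[
Q(f,f)=\int_{\R^3}\int_{\mathbb S^2}|z|^\gamma b(\theta)\big(f'f_*'-ff_*\big)\,d\sigma\,dv_*.
\]
Here
\[
z=v-v_*,\quad \bar v=\frac{v+v_*}2,\quad v'=\bar v+\frac{|z|}2\sigma,\quad v_*'=\bar v-\frac{|z|}2\sigma,\quad\cos\theta=\sigma\cdot\frac z{|z|}.
\]
As usual, $b$ is symmetrized so that it vanishes for $\theta>\pi/2$. We assume
\begin{equation}\label{kernel}
-1\le\gamma<1,\qquad 0<s<1,\qquad c\,\theta^{-2-2s}\le b(\theta)\le C\theta^{-2-2s}\quad(0<\theta\le\pi/2).
\end{equation}
A repulsive force $r^{-p}$ gives $\gamma=\frac{p-5}{p-1}$ and $s=\frac1{p-1}$, so \eqref{kernel} holds for every $p\ge3$.

The boundary condition combines inflow, diffuse reflection and specular reflection, with weights $\delta_i\ge0$ satisfying $\delta_1+\delta_2+\delta_3=1$:
\begin{equation}\label{BC}
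\begin{split}
f(0,v)&=\delta_1Jg(v)+\delta_2J_0M_0(v)+\delta_3f(0,\tilde v),\qquad(v_1>0)\\
f(1,v)&=\delta_1Jg(v)+\delta_2J_1M_1(v)+\delta_3f(1,\tilde v).\qquad(v_1<0)
\end{split}
\end{equation}
Here $\tilde v=(-v_1,v_2,v_3)$, and the outgoing fluxes are
\[
J_0=\int_{v_1<0}|v_1|f(0,v)\,dv,\qquad J_1=\int_{v_1>0}|v_1|f(1,v)\,dv,\qquad J=J_0+J_1.
\]
The wall Maxwellians
\[
M_i(v)=\frac1{2\pi T_i^2}\exp\Big(-\frac{|v-u_i|^2}{2T_i}\Big)\qquad(i=0,1)
\]
have arbitrary temperatures $T_i>0$ and arbitrary velocities $u_i$ parallel to the walls.

For $\delta_1=0$, \eqref{BC} is Maxwell's boundary condition, and \eqref{BE} is the problem of heat transfer and Couette flow. For $\delta_1>0$, the inflow profile $g$ is given and its amplitude $J$ is an unknown that goes with the mass constraint, as in \cite{AN98}. Dividing $f$ by ${\rm Kn}$ only changes $m$, so we take ${\rm Kn}=1$ from now on.

\subsection{Notations:}
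\begin{itemize}
\item $c$ and $C$ are positive constants that may depend on the data, but not on $x$ or on the approximation index $n$. We write $A\preceq B$ for $A\le CB$.
\item $\jv=(1+|v|^2)^{1/2}$, and $B(V,R)$ is the ball of center $V$ and radius $R$.
\item $\Delta\varphi=\varphi'+\varphi_*'-\varphi-\varphi_*$. We denote by $[\varphi]$ the supremum of $|\nabla^2\varphi|$ on $B(\bar v,|z|/2)$, and by $\alpha$ the azimuth of $\sigma$ around $z$.

The function $u(\sigma)=\varphi(\bar v+|z|\sigma/2)+\varphi(\bar v-|z|\sigma/2)$ is even on the unit ball, so $|\nabla u|+|\nabla^2u|\preceq|z|^2[\varphi]$ there. Since $\Delta\varphi=u(\sigma)-u(z/|z|)$, Taylor's formula gives
\begin{equation}\label{taylor}
|\Delta\varphi|\preceq\theta|z|^2[\varphi],\qquad\Big|\int_0^{2\pi}\Delta\varphi\,d\alpha\Big|\preceq\theta^2|z|^2[\varphi].
\end{equation}
\item We set $S\varphi=\int b\,\Delta\varphi\,d\sigma$, where $\alpha$ is integrated first, and
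\[
\langle Q(f,f),\varphi\rangle=\frac12\iint ff_*|z|^\gamma S\varphi\,dv\,dv_*.
\]
By \eqref{taylor},
\begin{equation}\label{Sbound}
|S\varphi|\preceq|z|^2[\varphi],\qquad\text{and}\qquad|S\varphi|\le C_\varphi|z|^{2s}\ \text{ if }\varphi\in C_c^\infty(\R^3).
\end{equation}
\item The entropy production is
\[
D(f)=\frac14\iiint|z|^\gamma b\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma\,dv\,dv_*.
\]
\item If $h(v)\geq0$ has density $\rho_h$ and covariance matrix $\Theta$, its critical temperature tensor is $\mathcal T_{-1/2}[h]=\frac12\big(({\rm tr}\,\Theta)\mathbb I_3-\Theta\big)$. For $|\kappa|=1$,
\begin{equation}\label{tensor}
4\rho_h^2\,\kappa^\top\mathcal T_{-1/2}[h]\,\kappa=\iint hh_*|z\times\kappa|^2\,dv\,dv_*.
\end{equation}
\end{itemize}

\noindent{\bf (P) Assumptions on the boundary data:}

\noindent$(P_1)$ $g\ge0$, $\int|v_1|g\,dv=1$, and $\int|v_1|g\,(\jv^k+|\log g|)\,dv<\infty$ for every $k$.

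\noindent$(P_2)$ $\delta_3<1$. If $\delta_2=0$, then $g>0$ almost everywhere on $\{v_1>0\}$.

\subsection{Main result 1: existence}
We use the following notion of solution.

\begin{definition}\label{def}
A function $f\ge0$ with mass $m$ and $\jv^{\gamma+2}f\in L^1((0,1)\times\R^3)$ is a weak solution of \eqref{BE}, \eqref{BC} if it has nonnegative traces $f(0,\cdot),f(1,\cdot)\in L^1(|v_1|dv)$ satisfying \eqref{BC} in the following sense. For each $\varphi\in C_c^\infty(\R^3)$, the function $\langle Q(f,f),\varphi\rangle$ is in $L^1(0,1)$, and for almost every $x$,
\begin{align*}
\int v_1\varphi f(x,v)\,dv&=\int v_1\varphi f(0,v)\,dv+\int_0^x\langle Q(f,f),\varphi\rangle\,dx'\\
&=\int v_1\varphi f(1,v)\,dv-\int_x^1\langle Q(f,f),\varphi\rangle\,dx'.
\end{align*}
\end{definition}

\begin{theorem}\label{Main1}{\bf[Existence]}
Assume \eqref{kernel}, $(P_1)$ and $(P_2)$. For every $m>0$, the problem \eqref{BE}, \eqref{BC} has a weak solution with $J>0$ and the following properties.

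\noindent$(1)$ The entropy production and a flux of third order are bounded:
\[
\int_0^1D(f)\,dx+\operatorname*{ess\,sup}_x\int v_1^2\jv f\,dv<\infty.
\]
$(2)$ $\sqrt f\in L^2\big(0,1;H^s_{\rm loc}(\R^3)\big)$.

\noindent$(3)$ There is $c>0$ such that, for almost every $x$, all $U\in\R^3$ and all $|\kappa|=1$,
\[
\int f(x,v)\big\{|v-U|^2-((v-U)\cdot\kappa)^2\big\}\,dv\ge c.
\]
\end{theorem}

\subsection{Main result 2: hard and Maxwellian potentials}
For $\gamma\ge0$ we also control all moments, so that the stress and the heat flux are well defined.

\begin{theorem}\label{Main2}{\bf[Moments and conservation laws]}
Let $0\le\gamma<1$. The solution of Theorem \ref{Main1} satisfies, for every $k$,
\[
\int_0^1\!\!\int\jv^kf\,dv\,dx+\operatorname*{ess\,sup}_x\int v_1^2\jv^kf\,dv+\sum_{i=0,1}\int|v_1|\jv^kf(i,v)\,dv<\infty.
\]
The fluxes $\int v_1(1,v,|v|^2)f\,dv$ are independent of $x$ and equal to their values on both walls.
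\end{theorem}

\begin{remark}
No smallness is required in either theorem. We do not prove uniqueness or smoothness, and we do not treat $\gamma<-1$. For $\gamma<0$ we do not show that the energy is finite.
\end{remark}

The main difficulty is that the conservation laws control $\int v_1^2f\,dv$, but not the density. Mass could accumulate on the plane $v_1=0$, or in a thin cold layer in $x$. The singularity of $b$ acts against this, but only where the collision operator is known to be coercive.

Our starting point is an idea of Brull and Yun \cite{BY} for the ES-BGK model with the correct Prandtl number. They write $\kappa^\top\mathcal T_{-1/2}\kappa$ as the total temperature minus a directional temperature, and bound it from below by the same expression for the incoming data. We use this quantity for the Boltzmann operator. Let $h$ be the part of $f$ in a bounded set away from $v_1=0$. In the Fourier estimate of \cite{ADVW}, the symbol of the diffusion caused by $h$ is at least
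\[
c\,\rho_h\,\big(\kappa^\top\mathcal T_{-1/2}[h]\,\kappa\big)\,|\xi|^{2s},\qquad\kappa=\xi/|\xi|,
\]
for large $|\xi|$. No pointwise bound on the density or on the entropy of $f$ is needed.

In \cite{BY}, the boundary data reach the interior through the mild form of the equation, which is not available here. We replace it by the test function
\[
\big(r(x)-|v-V|^2\big)_+,
\]
where $|V|$ is large and $r$ increases with $x$. By convexity, only the first two moments of the velocity jumps enter the estimate, and these are finite without cutoff. The radius has to grow by $O(|V|^{(1+\gamma)/2})$ across the slab, which is small compared with $|V|$. Hence $f$ has mass near $V$ at every $x$. Three non-collinear choices of $V$ then bound the tensor from below.

\subsection{Literature review}
We begin with large data under angular cutoff. Measure solutions in a slab were found in \cite{ACI}, and $L^1$ solutions in \cite{AN95}, both with truncations at small velocities. Arkeryd and Nouri removed these truncations for inflow data \cite{AN98}, for diffuse reflection \cite{AN00}, and between cylinders \cite{AN05}. These are the closest predecessors of this paper. From them we take the prescribed mass, the use of mass as a space variable, and the comparison argument in Lemma \ref{equi}. For relaxation models in a slab, see \cite{Ukai,BaY,BY,EM}.

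Near a Maxwellian and with cutoff, stationary solutions are constructed for non-isothermal walls in \cite{EGKM,Med} and for Couette flow in \cite{DLY,CZ}.

For long-range forces, the general theory of the Cauchy problem gives renormalized solutions with a defect measure \cite{AV}. In the presence of boundaries, the results we know are perturbative \cite{DLSS,Deng,CM} or conditional \cite{OS}. Kim and Seo \cite{KS} recently constructed stationary states of the Landau--Coulomb equation that are close to a Maxwellian.

Several tools below are known. The cancellation and Fourier estimates are from \cite{ADVW}, and they are applied to sequences of kernels in \cite{AV}. Coercivity under non-concentration or directional pressure conditions appears in \cite{GS,FRW}. The treatment of small relative velocities by the entropy production is Villani's \cite{V}. Cercignani \cite{Cer} used the entropy production to control transverse relative velocities in one space dimension. Lemma \ref{povzner} is an anisotropic relative of Povzner's inequality.

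The paper proceeds as follows. Section 2 solves a problem with bounded kernel. Section 3 gives estimates that are uniform in the approximation, including the lower bound for the temperature tensor. Section 4 passes to the limit and proves Theorem \ref{Main1}. Section 5 contains the proof of Theorem \ref{Main2}.

\section{Approximation scheme and solution space}

For $n\ge2$, put
\[
\e=1/n,\qquad\Phi_n(r)=\min\{r^\gamma,n\},\qquad b_n=\min\{b,n^{2+2s}\}.
\]
We define $Q_n$, $S_n$ and $D_n$ with the kernel $B_n=\Phi_n(|z|)b_n(\theta)$. The bounds \eqref{Sbound} hold for $S_n$ uniformly in $n$. Moreover $b_n\ge c$ for $\theta\le\pi/2$, and
\begin{equation}\label{bn}
\int_{1/K\le\theta\le2/K}b_n\,d\sigma\ge cK^{2s}\qquad(2\le K\le n).
\end{equation}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $H(F)=F\log(F/\mu)-F+\mu\ge0$. We will use Young's inequality
\begin{equation}\label{young}
\tau F\le H(F)+\mu e^\tau\qquad(\tau\in\R).
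\end{equation}

We look for $F(y,v)$ on $0<y<m$, with density $\rho=\int F\,dv$, such that
\begin{equation}\label{app}
v_1\partial_yF=\frac1\rho Q_n(F,F)+\e\jv(\mu-F).
\end{equation}
The incoming trace $\Fi$ is $F(0,v)$ for $v_1>0$ and $F(m,v)$ for $v_1<0$. The outgoing trace $\Fo$ consists of the other two halves. The boundary condition is
\begin{equation}\label{appBC}
\Fi(v)=E_t(v)+\delta_3\Fo(\tilde v),
\end{equation}
where
\[
E_t=\delta_1g+\delta_2\big(tM_01_{v_1>0}+(1-t)M_11_{v_1<0}\big)+\e\mu.
\]
We require $t=J_0/J$, where the fluxes are computed from $\Fo$.

\begin{proposition}\label{exist}
The problem \eqref{app}, \eqref{appBC} with $t=J_0/J$ has a solution $F\ge c_n\mu$, which is absolutely continuous in $y$ for almost every $v$. All velocity moments of $F$ and of $|v_1|\Fo$ are integrable, and
\begin{equation}\label{entropy}
\int|v_1|H(\Fo)\,dv+\int_0^m\frac{D_n(F)}\rho\,dy+\e\int_0^m\!\!\int\jv H(F)\,dv\,dy\le C.
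\end{equation}
\end{proposition}

Fix $\Lambda\ge\sup_z\int B_n\,d\sigma$. For $G\ge0$ define
\[
G^\sharp=G+\frac{Q_n(G,G)}{\Lambda\rho_G}\ge0,
\]
with $G^\sharp=0$ where $\rho_G=0$. The following standard fact makes the scheme stable.

\begin{lemma}\label{kac}
$\int G^\sharp dv=\int G\,dv$ and $\int H(G^\sharp)\,dv\le\int H(G)\,dv$.
\end{lemma}
\begin{proof}
Let $p=G/\rho_G$ and
\[
q(v,v_*)=pp_*+\frac1\Lambda\int B_n(p'p_*'-pp_*)\,d\sigma.
\]
This is a probability density, and both of its marginals equal $G^\sharp/\rho_G$. Since $\mu'\mu_*'=\mu\mu_*$, the ratio $q/(\mu\mu_*)$ is a convex combination of values of $pp_*/(\mu\mu_*)$. Jensen's inequality and the pre-post collisional change of variables give
\[
\iint q\log\frac q{\mu\mu_*}\le2\int p\log\frac p\mu.
\]
The left side is at least the sum of the relative entropies of the two marginals.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
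(a) The linear problem: Given $G\geq 0$ and $t\in[0,1]$, let $F$ solve
\[
v_1\partial_yF=\Lambda(G^\sharp-F)+\e\jv(\mu-F)
\]
with \eqref{appBC}. For each pair $v,\tilde v$ this is a system of two linear ordinary differential equations. It has a unique solution because $\delta_3<1$. The terms $\e\jv\mu$ and $\e\mu$ give $F\ge c_n\mu$. Integrating, we find
\begin{equation}\label{lin}
\begin{split}
&\iint(\Lambda+\e\jv)\jv^kF+(1-\delta_3)\int|v_1|\jv^k\Fo\\
&\qquad=\iint\jv^k(\Lambda G^\sharp+\e\jv\mu)+\int|v_1|\jv^kE_t.
\end{split}
\end{equation}
By convexity of $H$,
\begin{equation}\label{conv}
H(\Fi)(v)\le\delta_3H(\Fo)(\tilde v)+(1-\delta_3)H\Big(\frac{E_t}{1-\delta_3}\Big)(v).
\end{equation}
By $(P_1)$, the integral of the last term against $|v_1|dv$ is at most a constant $C_0$. Convexity also gives
\[
v_1\partial_yH(F)\le\Lambda H(G^\sharp)-(\Lambda+\e)H(F).
\]
With Lemma \ref{kac}, this yields
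\begin{equation}\label{contr}
(\Lambda+\e)\iint H(F)\le\Lambda\iint H(G)+C_0.
\end{equation}

\noindent(b) The solution space: Let $\Omega_n$ be the set of $G\in L^1((0,m)\times\R^3)$ such that
\begin{itemize}
\item $G\ge0$ and $\iint H(G)\le C_0/\e$;
\item $v_1\partial_yG$ is a measure of total variation at most $K_n$.
\end{itemize}
This set is convex and contains $\mu$. It is weakly compact by \eqref{young} and the Dunford--Pettis theorem, and hence weakly metrizable. By \eqref{contr}, and by \eqref{lin} with $k=0$, the map
\[
(G,t)\mapsto\big(F,J_0/J\big)
\]
sends $\Omega_n\times[0,1]$ into itself if $K_n$ is large.

\noindent(c) Continuity: Let $G_j\rightharpoonup G$ in $\Omega_n$ and $t_j\to t$. If $\varphi\in C_c^\infty$ vanishes near $v_1=0$, then $\int G_j\varphi\,dv$ is bounded in $BV(0,m)$, so it converges in $L^1(0,m)$. By equi-integrability and tightness, the same convergence holds for every bounded continuous $\varphi$.

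Along a subsequence, $G_j(y,\cdot)\to G(y,\cdot)$ narrowly for almost every $y$. For $\varphi\in C_c$, the kernel $\Phi_nS_n\varphi$ is bounded and continuous. Therefore $\int G_j^\sharp\varphi\,dv\to\int G^\sharp\varphi\,dv$ almost everywhere, and in $L^1(0,m)$ by Vitali's theorem. Lemma \ref{kac} shows that $\{G_j^\sharp\}$ is weakly compact, so $G_j^\sharp\rightharpoonup G^\sharp$.

By \eqref{lin}, $F$ and $|v_1|\Fo$ are bounded affine functions of $(G^\sharp,t)$ with values in $L^1$. Also $J\ge c_n$. Thus the map is weakly continuous. The Schauder--Tychonoff theorem gives a fixed point, and this fixed point solves \eqref{app}.

\noindent(d) Moments and entropy: We have $\int\jv^kF^\sharp dv\le C_k\int\jv^kF\,dv$, so \eqref{lin} gives all moments by induction on $k$.

The loss and gain parts of $Q_n(F,F)/\rho$ are bounded by $\Lambda F$ and $\Lambda F^\sharp$. Both are integrable against $|\log(F/\mu)|$, by \eqref{young} and $F\ge c_n\mu$. We may therefore multiply \eqref{app} by $\log(F/\mu)$, integrate and symmetrize. Then \eqref{conv} and $(\mu-F)\log(F/\mu)\le-H(F)$ give \eqref{entropy}.
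\end{proof}

\section{Uniform-in-$n$ estimates}

We return to the physical variable by $dx=dy/\rho$ and keep the name $F$. On $(0,L)$, where $L=\int_0^m\rho^{-1}dy$, we have
\begin{equation}\label{appx}
v_1\partial_xF=Q_n(F,F)+\e\rho\jv(\mu-F),\qquad\int_0^L\rho\,dx=m.
\end{equation}
We abbreviate $D_n=D_n(F)$, so that $\int_0^LD_n\,dx\le C$ by \eqref{entropy}. For $\varphi(v)$ of polynomial growth,
\begin{equation}\label{test}
\Big[\int v_1\varphi F\,dv\Big]_0^x=\int_0^x\langle Q_n,\varphi\rangle\,dx'+\e\int_0^x\rho\int\jv\varphi\,(\mu-F)\,dv\,dx',
\end{equation}
where $\langle Q_n,\varphi\rangle=\frac12\iint FF_*\Phi_nS_n\varphi$. We write $\langle Q_n,\varphi\rangle_{\mathcal O}$ when this integral is restricted to a set $\mathcal O$ of values of $|z|$.

One of $t$ and $1-t$ is at least $1/2$. We pass to a subsequence and, if necessary, exchange the walls by $(x,v)\mapsto(L-x,\tilde v)$. By $(P_2)$, we may then assume that
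\begin{equation}\label{wall}
F(0,v)\ge g_0(v)>0\qquad\text{for almost every $v$ with }v_1>0,
\end{equation}
where $g_0$ does not depend on $n$. Set
\begin{gather*}
P=\int v_1^2F\,dv,\qquad X=\int v_1^2\jv F\,dv,\qquad A=\int\jv^2\Phi_n(\jv)F\,dv,\\
W^0=\iint_{|z|\le1}FF_*|z|^2,\qquad W^1=\iint_{|z|>1}FF_*\Phi_n|z|^2,\qquad W=W^0+W^1.
\end{gather*}
Since $\gamma\ge-1$, we have $A\ge\int\jv F\,dv\ge\rho$. The following proposition collects the estimates of this section.

\begin{proposition}\label{uniform}
The following hold for large $n$.

\noindent$(1)$ $c\le L\le C$, and $\sup_xX+\int_0^L(W+A)\,dx\le C$.

\noindent$(2)$ For each $\chi\in C_c^\infty(\R^3)$ and almost every $x$,
\[
\int\min\{\langle\xi\rangle,n\}^{2s}\,\big|\widehat{\chi\sqrt F}(\xi)\big|^2d\xi\le C_\chi(\rho+W+D_n).
\]
$(3)$ For $0<r<1<R$, $K\ge2$ and almost every $x$,
\[
\iint_{|z|>r,\ |v|,|v_*|\le R}FF_*\le C_{r,R}\Big(K+\frac{D_n}{\log K}\Big).
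\]
\end{proposition}

The proof is given in Lemmas \ref{flux}--\ref{equi}.

\begin{lemma}\label{flux}
We have
\[
\int|v_1|\jv^2(\Fi+\Fo)\,dv+\e\int_0^L\rho\int\jv^3F\,dv\,dx\le C,
\]
and $\e\int_0^L\rho\int\jv^2F\,dv\,dx\to0$. Moreover $J\to1$, and $c\le P(x)\le C$ for large $n$.
\end{lemma}
\begin{proof}
The first estimate follows from \eqref{entropy}, \eqref{appBC}, and \eqref{young} with $\tau=|v|^2/4$. The choice $\tau=K\jv$ gives
\[
\e\int_0^L\rho\int\jv^2F\,dv\,dx\le C/K+C_K\e,
\]
which proves the second claim. Now \eqref{test} with $\varphi=1$ reads $(1-\delta_3)J=\delta_1+\delta_2+o(1)$, so $J\to1$. With $\varphi=v_1$ it reads $P(x)=P(0)+o(1)$. Finally $P(0)\le C$ by the first estimate, and $P(0)\ge c$ by \eqref{wall}.
\end{proof}

A direct computation gives
\begin{equation}\label{iso}
S_n(v_1^2)=\beta_n\big(|z|^2-3z_1^2\big),\qquad c\le\beta_n=\frac14\int b_n\sin^2\theta\,d\sigma\le C.
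\end{equation}
We use this identity twice, first for small and then for large relative velocities.

\begin{lemma}\label{near}
We have $W^0\preceq\rho+D_n$. If $\nabla^2\varphi$ is bounded and $0<r\le1$, then
\[
\big|\langle Q_n,\varphi\rangle_{|z|\le r}\big|\preceq\|\nabla^2\varphi\|_\infty\,r^{1+\gamma/2}(\rho+D_n).
\]
\end{lemma}
\begin{proof}
For a weight $\omega=\omega(|z|)$, the pre-post change of variables gives
\[
\iiint\omega B_nFF_*\Delta\varphi=\frac12\iiint\omega B_n(FF_*-F'F_*')\Delta\varphi.
\]
We use $(\sqrt p-\sqrt q)^2\le\frac14(p-q)\log(p/q)$, the Cauchy--Schwarz inequality, and the first bound in \eqref{taylor}. This yields
\begin{equation}\label{Hform}
\Big|\iint\omega FF_*\Phi_nS_n\varphi\Big|\preceq\|\nabla^2\varphi\|_\infty D_n^{1/2}\Big(\iint\omega^2FF_*\Phi_n|z|^4\Big)^{1/2}.
\end{equation}
Take $\varphi=v_1^2$ and $\omega=1_{|z|\le1}/\Phi_n$. Since $\Phi_n\ge|z|^2$ for $|z|\le1$, \eqref{iso} gives
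\[
W^0\le3\iint FF_*z_1^2+C(D_nW^0)^{1/2}\le6\rho P+C(D_nW^0)^{1/2}.
\]
This proves the first claim. The second follows from \eqref{Hform} with $\omega=1_{|z|\le r}$.
\end{proof}

In particular, by \eqref{Sbound},
\begin{equation}\label{Qbound}
|\langle Q_n,\varphi\rangle|\preceq\|\nabla^2\varphi\|_\infty(\rho+D_n+W^1).
\end{equation}

\begin{lemma}\label{mom}
We have $\sup_xX+\int_0^L(W+A)\,dx\le C$ and $L\le C$. There is a fixed $R_0$ such that $\int_{B(0,R_0)}F\,dv\ge c$ for all $x$.
\end{lemma}
\begin{proof}
Put $\bar X=\sup_xX$ and $\bar W=\int_0^LW^1dx$. Both are finite by Proposition \ref{exist} and \eqref{test}. If $|\varphi|\le\jv^2$, Lemma \ref{flux} bounds the wall terms and the last term of \eqref{test}. The function $\varphi=v_1\jv$ has bounded Hessian, so \eqref{Qbound} gives
\begin{equation}\label{XW}
\bar X\preceq1+\bar W.
\end{equation}
Next take $\varphi=v_1^2$ and $x=L$. By \eqref{iso} and Lemma \ref{near},
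\[
\bar W\le C+3\int_0^L\iint_{|z|>1}FF_*\Phi_nz_1^2\,dx.
\]
If $\gamma\le0$, then $\Phi_n\le1$ in this integral, and $\bar W\le C$. If $\gamma>0$, we use
\[
3\Phi_nz_1^2\le\tfrac12\Phi_n|z|^2+C|z_1|^{2+\gamma},\qquad\int|v_1|^{2+\gamma}F\,dv\le P^{1-\gamma}X^\gamma,
\]
and obtain $\bar W\preceq1+\bar X^\gamma$. Since $\gamma<1$, \eqref{XW} bounds $\bar X$ and $\bar W$ in both cases.

Now
\[
c\le P\le R_0^2\int_{B(0,R_0)}F\,dv+\frac{\bar X}{R_0},
\]
which gives the last claim for large $R_0$. In particular $\rho\ge c$, so $L\le m/c$. Restricting $W^1$ to $|v_*|\le R_0$ and $|v|\ge2R_0+2$ gives $A\preceq\rho+W^1$.
\end{proof}

The next lemma carries the boundary data into the slab and bounds the temperature tensor from below.

\begin{lemma}\label{pen}
There is $R_1$ with the following properties.

\noindent$(1)$ If $|V|\ge R_1$ and $V_1\ge|V|/2$, there is $c_V>0$ such that
\[
\int_{B(V,|V|/10)}F(x,v)\,dv\ge c_V\qquad(0\le x\le L).
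\]
$(2)$ Let $R\ge R_1$. Let $\mathcal B_R$ be the union of the three balls $B(V,|V|/10)$ with
\[
V=Re_1,\qquad V=2Re_1,\qquad V=R(e_1+e_2).
\]
Put $h=F1_{\mathcal B_R}$. Then, for all $x$ and all $|\kappa|=1$,
\[
c_R\le\rho_h\le C,\qquad\kappa^\top\mathcal T_{-1/2}[h]\,\kappa\ge c_R.
\]
\end{lemma}
\begin{proof}
(1) Put $R=|V|$ and $\ell(v)=|v-V|^2$. The average of $v'-v$ over $\alpha$ is $-z\sin^2(\theta/2)$, and $|v'-v|^2=|z|^2\sin^2(\theta/2)$. Hence
\[
\int b_n(\ell'-\ell)\,d\sigma=\big(|z|^2-2z\cdot(v-V)\big)\int b_n\sin^2(\theta/2)\,d\sigma,
\]
and the last integral is bounded uniformly in $n$.

Let $|v-V|\le R/10$. If $|v_*|\le4R$, then
\[
\Phi_n|z|(|z|+R)\preceq R^{\gamma+2},
\]
because $\gamma+1\ge0$. If $|v_*|>4R$, the same expression is $\preceq\js^2\Phi_n(\js)$. Therefore
\begin{equation}\label{drift}
\iint B_nF_*(\ell'-\ell)\,d\sigma\,dv_*\le C_1R^{\gamma+2}A(x),
\end{equation}
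with $C_1$ independent of $V$. Define
\[
r(x)=1+4C_1R^{\gamma+1}\int_0^xA\,dx',\qquad\varphi(x,v)=\big(r(x)-\ell(v)\big)_+.
\]
By Lemma \ref{mom} and $\gamma<1$, we have $r\le R^2/100$ once $R\ge R_1$. Thus $\varphi$ is supported in $B(V,R/10)$, where $v_1\ge R/4$ and $\jv\preceq v_1$.

The positive part is a convex function, so
\[
\varphi(x,v')-\varphi(x,v)\ge-1_{\ell<r}\,(\ell'-\ell).
\]
Let $N(x)=\int v_1\varphi F\,dv$. We use $\langle Q_n,\varphi\rangle=\iiint B_nFF_*(\varphi'-\varphi)$, together with \eqref{appx} and \eqref{drift}, to get
\[
\frac{dN}{dx}\ge\int_{\ell<r}F\Big(v_1\frac{dr}{dx}-C_1R^{\gamma+2}A\Big)dv-C\e\rho N\ge-C\e\rho N.
\]
By \eqref{wall},
\[
N(x)\ge e^{-Cm}N(0)\ge e^{-Cm}\int v_1(1-\ell)_+\,g_0\,dv>0.
\]
Since $v_1\varphi\le R^3$, this proves (1).

\noindent(2) On $\mathcal B_R$ we have $v_1\ge R/2$, so $\rho_h\le4P/R^2$. The lower bound on $\rho_h$ follows from (1).

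Given $\kappa$, one of $|e_1\times\kappa|$ and $|e_2\times\kappa|$ is at least $1/\sqrt2$. The centers of the second and third balls differ from the center of the first by $Re_1$ and $Re_2$. In each of these two pairs of balls, the radii add up to at most $3R/10$. Hence, for one of the two pairs,
\[
|z\times\kappa|\ge2R/5
\]
whenever $v$ lies in one ball and $v_*$ in the other. We conclude by (1) and \eqref{tensor}.
\end{proof}

We now recall two facts from \cite{ADVW}, in the form needed for integrable kernels supported in $\theta\le\pi/2$. The first is the change of variables in the cancellation lemma. For fixed $v_*$,
\begin{equation}\label{cancel}
\iint B(|z|,\theta)F(v')\,d\sigma\,dv=\iint\frac1{\cos^3(\theta/2)}B\Big(\frac{|z|}{\cos(\theta/2)},\theta\Big)F(v)\,d\sigma\,dv.
\end{equation}
The second is a Fourier inequality. For $0\le h\in L^1$ and $u\in L^2$,
\begin{equation}\label{fourier}
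\iiint b_nh_*(u'-u)^2\ge c\int|\hat u(\xi)|^2\int b_n(\theta)\big(\hat h(0)-|\hat h(\xi^-)|\big)\,d\sigma\,d\xi.
\end{equation}
Here $c$ is an absolute constant and $\xi^-=(\xi-|\xi|\sigma)/2$. On the right side, $\theta$ is the angle between $\sigma$ and $\xi$.

\begin{lemma}\label{coer}
Proposition \ref{uniform} $(2)$ holds.
\end{lemma}
\begin{proof}
Choose $R\ge R_1$ with ${\rm supp}\,\chi\subset B(0,R/2)$. Let $h=F1_{\mathcal B_R}$ and $u=\chi\sqrt F$. The constants in this proof may depend on $\chi$.

\noindent(a) Entropy production: Let $\Psi(r)=\min\{r^2,r^{-1}\}$, so that $\Psi\le\Phi_n$. Replacing $\Phi_n$ by $\Psi$ decreases the entropy production. Using also $p\log(p/q)\ge(\sqrt p-\sqrt q)^2+p-q$, we get
\[
D_n\ge\iiint\Psi b_nF_*F\log\frac F{F'}\ge\iiint\Psi b_nF_*(\sqrt{F'}-\sqrt F)^2-\iiint\Psi b_nF_*(F'-F).
\]
Since $|r\Psi'|\le2\Psi$, formula \eqref{cancel} bounds the last integral by $C\iint FF_*\Psi\le CW$. The vanishing of $\Psi$ at $z=0$ is what gives $W$ here instead of $\rho^2$.

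\noindent(b) Localization: We have
\[
(u'-u)^2\le2\chi^2(\sqrt{F'}-\sqrt F)^2+2F'(\chi'-\chi)^2.
\]
If $v_*\in\mathcal B_R$ and $\chi(v)\ne0$, then $2R/5\le|z|\le3R$, so $\Psi\ge c$. If $v_*\in\mathcal B_R$ and $\chi'\neq\chi$, then $|z|\preceq R$, because $|z|\le\sqrt2|v'-v_*|$. Hence $(\chi'-\chi)^2\preceq\theta^2$. Applying \eqref{cancel} to the kernel $\theta^2b_n$ and using (a), we obtain
\begin{equation}\label{local}
\iiint b_nh_*(u'-u)^2\preceq D_n+W+\rho.
\end{equation}

\noindent(c) The symbol: For every $\eta\in\R^3$,
\[
\hat h(0)-|\hat h(\eta)|\ge\frac{\hat h(0)^2-|\hat h(\eta)|^2}{2\rho_h}=\frac1{2\rho_h}\iint hh_*\big(1-\cos(\eta\cdot z)\big).
\]
Let $\kappa=\xi/|\xi|$ and fix $\theta$. With a suitable origin for the azimuth $\alpha$ around $\kappa$,
\[
\xi^-\cdot z=a_0+a_1\cos\alpha,\qquad a_1=\tfrac12|\xi|\sin\theta\,|z\times\kappa|.
\]
The average of $1-\cos(\xi^-\cdot z)$ over $\alpha$ is $1-\mathsf J(a_1)\cos a_0$, where $\mathsf J$ is the Bessel function of order zero. This is at least
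\[
1-|\mathsf J(a_1)|\ge c\min\{a_1^2,1\}\ge c\,|z\times\kappa|^2\min\{|\xi|^2\theta^2,1\},
\]
since $z$ is bounded on $\mathcal B_R\times\mathcal B_R$. For $|\xi|\ge2$, we use \eqref{tensor}, and \eqref{bn} with $K=\min\{|\xi|,n\}$, to find
\[
\int b_n\big(\hat h(0)-|\hat h(\xi^-)|\big)d\sigma\ge c\,\rho_h\,\big(\kappa^\top\mathcal T_{-1/2}[h]\,\kappa\big)\min\{|\xi|,n\}^{2s}.
\]
The claim follows from Lemma \ref{pen} (2), \eqref{fourier} and \eqref{local}. The frequencies $|\xi|\le2$ contribute at most $C\rho$.
\end{proof}

\begin{lemma}\label{equi}
Proposition \ref{uniform} $(3)$ holds, and $L\ge c$.
\end{lemma}
\begin{proof}
For $K\ge2$, we distinguish the cases $FF_*\le KF'F_*'$ and $FF_*>KF'F_*'$ to get
\begin{equation}\label{Ktrick}
FF_*\le KF'F_*'+\frac2{\log K}(FF_*-F'F_*')\log\frac{FF_*}{F'F_*'}.
\end{equation}
Fix $v,v_*$ with $|z|>r$. Under the uniform measure on $\mathbb S^2$, the coordinate $\sigma_1$ is uniform on $[-1,1]$. Therefore the set
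\[
\Sigma=\big\{\sigma:\ |v_1'|\ge r/8,\ |v_{*1}'|\ge r/8\big\}
\]
covers at least half of the sphere. It is invariant under $\sigma\mapsto-\sigma$, so it also covers at least half of the hemisphere $\theta\le\pi/2$.

We integrate \eqref{Ktrick} over that part of $\Sigma$, and over $|z|>r$, $|v|,|v_*|\le R$. On this set $B_n\ge c_{r,R}$, so the last term gives at most $C_{r,R}D_n/\log K$. By the pre-post change of variables, the first term gives at most
\[
CK\Big(\int_{|v_1|\ge r/8}F\,dv\Big)^2\le C_rKP^2.
\]
This proves (3).

Choose $R$ so that $\int_0^L\int_{|v|>R}F\le m/2$, which is possible by Lemma \ref{mom}. We apply (3) with $v\in B(0,R)$ and with $v_*$ in one of the balls of Lemma \ref{pen} (1), taken far from $B(0,R)$. This gives
\[
\int_{B(0,R)}F\,dv\preceq K+\frac{D_n}{\log K}.
\]
Thus $m/2\preceq KL+1/\log K$, and a large $K$ gives $L\ge c$.
\end{proof}

\section{Convergence of $f^n$}

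Write $F^n$, $L_n$, $t_n$ for the objects above, and define
\[
f^n(x,v)=L_nF^n(L_nx,v),\qquad0<x<1.
\]
Each $f^n$ has mass $m$. It solves $v_1\partial_xf^n=Q_n(f^n,f^n)$ up to an error that tends to zero in $L^1$, by Lemma \ref{flux}. Since $c\le L_n\le C$, the estimates of Section 3 hold for $f^n$ with new constants. We pass to subsequences without further mention.

\begin{proposition}\label{compact}
The sequence $\{f^n\}$ is relatively compact in $L^1((0,1)\times\R^3)$.
\end{proposition}
\begin{proof}
Since $\iint\jv f^n\le C$, it suffices to treat $q^n=\chi^2f^n$ with $\chi\in C_c^\infty$. For $|w|\le1$,
\[
|e^{i\xi\cdot w}-1|^2\preceq\big(|w|^{2s}+n^{-2s}\big)\min\{\langle\xi\rangle,n\}^{2s}.
\]
By Proposition \ref{uniform} (2), a translation by $w$ in velocity changes $\chi\sqrt{f^n}$ by $O(|w|^s+n^{-s})$ in $L^2_{x,v}$. Let $\zeta_\lambda$ be a mollifier in $v$ of width $\lambda\leq 1$. The Cauchy--Schwarz inequality then gives
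\begin{equation}\label{moll}
\|q^n-q^n*\zeta_\lambda\|_{L^1_{x,v}}\preceq\lambda^s+n^{-s}.
\end{equation}
The mass of $q^n*\zeta_\lambda$ in $\{|v_1|\le\eta\}$ is $O(\eta/\lambda)$. Hence
\begin{equation}\label{plane}
\lim_{\eta\to0}\limsup_{n\to\infty}\int_0^1\int_{|v_1|\le\eta}q^n\,dv\,dx=0.
\end{equation}

Let $\varphi\in C_c^\infty$ vanish near $v_1=0$. We apply \eqref{test} and \eqref{Qbound} to $\chi^2\varphi/v_1$, and see that $\int q^n\varphi\,dv$ is bounded in $W^{1,1}(0,1)$. By \eqref{plane}, $\int q^n\varphi\,dv$ is then relatively compact in $L^1(0,1)$ for every $\varphi\in C_c^\infty$.

The functions $\zeta_\lambda(v-\cdot)$ depend continuously on $v$ in the uniform norm, and $q^n*\zeta_\lambda$ has fixed compact support. Therefore $\{q^n*\zeta_\lambda\}_n$ is relatively compact in $L^1$ for each $\lambda$. We conclude by \eqref{moll}.
\end{proof}

We may now assume that $f^n\to f$ in $L^1$ and almost everywhere, and that $f^n(x,\cdot)\to f(x,\cdot)$ in $L^1(\R^3)$ for almost every $x$. The limit has mass $m$. Fatou's lemma applied to $A$ gives $\jv^{\gamma+2}f\in L^1$.

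\begin{proposition}\label{limitQ}
For every $\varphi\in C_c^\infty(\R^3)$,
\[
\langle Q_n(f^n,f^n),\varphi\rangle\to\langle Q(f,f),\varphi\rangle\quad\text{in }L^1(0,1).
\]
\end{proposition}
\begin{proof}
Let $0<r<1<R$. On $r<|z|\le R$, the kernels $\Phi_nS_n\varphi$ are uniformly bounded, have fixed compact support, and converge pointwise to $|z|^\gamma S\varphi$. Thus
\begin{equation}\label{middle}
\langle Q_n(f^n,f^n),\varphi\rangle_{r<|z|\le R}\to\langle Q(f,f),\varphi\rangle_{r<|z|\le R}
\end{equation}
for almost every $x$. By Proposition \ref{uniform} (3), the left side is equi-integrable in $x$. Hence \eqref{middle} holds in $L^1(0,1)$.

For the remaining values of $|z|$, Lemma \ref{near}, the second bound in \eqref{Sbound} and Lemma \ref{mom} give
\begin{equation}\label{rest}
\int_0^1\Big(\big|\langle Q_n(f^n,f^n),\varphi\rangle_{|z|\le r}\big|+\big|\langle Q_n(f^n,f^n),\varphi\rangle_{|z|>R}\big|\Big)dx\le C_\varphi\big(r^{1+\gamma/2}+R^{2s-2}\big).
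\end{equation}
By \eqref{middle} and \eqref{rest}, the right side of \eqref{middle} is Cauchy in $L^1(0,1)$ as $r\to0$ and $R\to\infty$. It also converges to $\langle Q(f,f),\varphi\rangle$ for almost every $x$, by dominated convergence, since
\[
|z|^\gamma|S\varphi|\le C_\varphi\jv^{\gamma+2}\js^{\gamma+2}.
\]
Combining this with \eqref{middle} and \eqref{rest} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
By \eqref{entropy} and \eqref{young}, the outgoing traces of $f^n$ converge weakly in $L^1(|v_1|dv)$. Let $L_n\to L_\infty>0$ and $t_n\to t$. The total outflux of $F^n$ tends to $1$ by Lemma \ref{flux}. The limiting fluxes are therefore
\[
J=L_\infty,\qquad J_0=tL_\infty,\qquad J_1=(1-t)L_\infty.
\]
Multiplying \eqref{appBC} by $L_n$, we see that the incoming traces also converge weakly and that the limits satisfy \eqref{BC}. Propositions \ref{compact} and \ref{limitQ} allow us to pass to the limit in \eqref{test}, both for almost every $x$ and at $x=1$. Hence $f$ is a weak solution.

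Properties (1) and (2) follow from \eqref{entropy}, Proposition \ref{uniform} and Fatou's lemma. For (3), let $h=f1_{\mathcal B_{R_1}}$, reflected if the walls were exchanged. The bounds of Lemma \ref{pen} pass to the limit, and for every $U$,
\[
c\le\iint hh_*|z\times\kappa|^2\le4\rho_h\int h\,|(v-U)\times\kappa|^2dv\le C\int f\,|(v-U)\times\kappa|^2dv.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{Main2}: moments of all orders}

Throughout this section $0\le\gamma<1$ and $Z=\jv+\js$. We have no pointwise bound on the energy density with which to close the usual Povzner estimate. We therefore use a weight that is largest on the plane $v_1=0$. Every error term will then carry a factor $v_1^2$ or $v_{*1}^2$.

\begin{lemma}\label{povzner}
For each $k\ge2$ there is a smooth function $\psi$, even in $v_1$, such that $\frac12\jv^k\le\psi\le\jv^k$ and, for large $n$,
\[
S_n\psi\le-Z^{k-2}|z|^2+C_kZ^{k-2}\big(v_1^2+v_{*1}^2\big).
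\]
\end{lemma}
\begin{proof}
For $K\ge2$ to be chosen, put
\[
\psi=\jv^k-\psi_1,\qquad\psi_1=\jv^k\,\vartheta\Big(\frac{Kv_1}{\jv}\Big),\qquad\vartheta(\tau)=\frac{\tau^2}{2(1+\tau^2)}.
\]
Then
\[
0\le\psi_1\le K^2v_1^2\jv^{k-2},\qquad|\nabla^2\psi_1|\preceq K^2\jv^{k-2}.
\]
In this proof the implicit constants depend on $k$ but not on $K$, and we take $n\ge K$.

If $|v_1|+|v_{*1}|>|z|/(100K)$, the claim follows from \eqref{Sbound}, with a constant $C_k$ that depends on $K$. Assume now that $|v_1|+|v_{*1}|\le|z|/(100K)$. Let $0<\lambda<1$. We bound $S_n\psi_1$ from below in three steps.

\noindent(a) The angles $\theta\le\lambda/K$: By \eqref{taylor}, their contribution has absolute value at most
\[
C\lambda^{2-2s}K^{2s}Z^{k-2}|z|^2.
\]

\noindent(b) The loss terms for $\theta>\lambda/K$: Their size is at most
\[
C(K/\lambda)^{2s}K^2Z^{k-2}\big(v_1^2+v_{*1}^2\big).
\]

\noindent(c) The gain terms for $\theta>\lambda/K$: These are nonnegative. With a suitable origin for $\alpha$,
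\[
\sigma_1=\frac{z_1}{|z|}\cos\theta+\Big(1-\frac{z_1^2}{|z|^2}\Big)^{1/2}\sin\theta\cos\alpha.
\]
For $1/K\le\theta\le2/K$ and $|\cos\alpha|\ge1/2$, we get $|\sigma_1|\ge1/(4K)$. Hence both $|v_1'|$ and $|v_{*1}'|$ are at least $|z|/(10K)$. By conservation of energy, one of $\langle v'\rangle$ and $\langle v_*'\rangle$ lies in $[Z/2,Z]$. Since $\vartheta(\tau)\ge\frac14\min\{\tau^2,1\}$ and $|z|\le Z$, it follows that
\[
\psi_1(v')+\psi_1(v_*')\ge cZ^{k-2}|z|^2.
\]
By \eqref{bn}, the gain terms contribute at least $cK^{2s}Z^{k-2}|z|^2$.

Finally, $|S_n\jv^k|\preceq Z^{k-2}|z|^2$. Altogether,
\[
S_n\psi\le\big(C+C\lambda^{2-2s}K^{2s}-cK^{2s}\big)Z^{k-2}|z|^2+C_{K,\lambda}Z^{k-2}\big(v_1^2+v_{*1}^2\big).
\]
We choose first $\lambda$ small and then $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Fix $k\ge2$. For the approximate solution $F$ on $(0,L)$, define
\[
I_k=\int|v_1|\jv^k\Fo\,dv+\int_0^L\iint FF_*\Phi_nZ^{k-2}|z|^2\,dx+\e\int_0^L\rho\int\jv^{k+1}F\,dv\,dx.
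\]
This is finite by Proposition \ref{exist}. Taking $\varphi=v_1\jv^{k-1}$ in \eqref{test} and using \eqref{Sbound}, we get
\begin{equation}\label{Xk}
\sup_x\int v_1^2\jv^{k-1}F\,dv\preceq1+I_k.
\end{equation}
Since $\Phi_n\ge1$ for $|z|\ge1$, the lower bound on the mass in $B(0,R_0)$ from Lemma \ref{mom} gives
\begin{equation}\label{Mk}
\int_0^L\int\jv^kF\,dv\,dx\preceq1+I_k.
\end{equation}

Now take $\varphi=\psi$ and $x=L$ in \eqref{test}. Since $\psi$ is even in $v_1$, \eqref{appBC} shows that the left side is at least $(1-\delta_3)\int|v_1|\psi\Fo\,dv-C$. By Lemma \ref{povzner} and $\Phi_n\le Z^\gamma$,
\[
I_k\preceq1+\int_0^L\Big(\rho\int v_1^2\jv^{k-2+\gamma}F\,dv+P\int\jv^{k-2+\gamma}F\,dv\Big)dx.
\]
We interpolate the first inner integral between $P$ and \eqref{Xk}, and the second between the total mass and \eqref{Mk}. This gives
\[
I_k\preceq1+I_k^{\frac{k-2+\gamma}{k-1}}+I_k^{\frac{k-2+\gamma}{k}}.
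\]
Both exponents are less than $1$, so $I_k\le C_k$ for large $n$. The moment bounds for $f$ and its traces now follow from \eqref{Xk}, \eqref{Mk}, \eqref{appBC} and lower semicontinuity.

These bounds also show that $\jv^kf^n\to\jv^kf$ in $L^1$, and that the traces converge weakly with every polynomial weight. Interpolating between $I_3$ and Lemma \ref{flux}, we get
\[
\e\int_0^L\rho\int\jv^3F\,dv\,dx\to0.
\]
We can therefore pass to the limit in \eqref{test} with $\varphi=1$, $v$ and $|v|^2$, for which the collision term vanishes. This gives the conservation laws.
\end{proof}

\end{document}
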